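\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tH}{\widetilde{H}}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}

\title{Exact formulas and a zero-one law for the homology\\ of locally defined random complexes}
\author{Claude}
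\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the integer homology of an arbitrary simplicial complex built from a binomial random graph or hypergraph by a monotone local rule. For every such rule on graphs, every degree $k$ and every rational $\alpha>0$, there is a window $n^{-\alpha}\log^6 n\le p\le n^{-\alpha+\eta}$ in which the rank and all torsion multiplicities of the $k$th homology group are, with high probability, exactly equal to fixed linear combinations of subgraph counts. In this window the torsion has bounded exponent, vanishing obeys a zero-one law, and the Betti numbers obey a law of large numbers. Under an explicit condition the formulas remain valid up to $p=1$. The main tool is a lifting theorem for integer marginals, which takes the place of spectral gap estimates. As an application, the $k$th homology of the neighborhood complex of $G(n,p)$ vanishes at $p=n^{-2/(k+2)+o(1)}$.
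\end{abstract}

\section{Introduction}

Let $G$ be a graph. The simplices of its \emph{clique complex} $\Cl(G)$ are the vertex sets of its complete subgraphs. The simplices of its \emph{neighborhood complex} $\N(G)$ are the vertex sets that have a common neighbor. We write $\tH_k$ for reduced homology, with integer coefficients unless others are shown, and \emph{w.h.p.} for ``with probability tending to $1$ as $n\to\infty$''. The model result on complexes built from the Erd\H{o}s--R\'enyi graph $G(n,p)$ is due to Kahle.

\begin{thm}[{\cite[Theorem 1.1]{K14}}]\label{t:kahle}
Let $k\ge1$ and $\epsilon>0$. If $np^{k+1}\ge(k/2+1+\epsilon)\log n$, then w.h.p. $\tH_k(\Cl(G(n,p));\bQ)=0$.
\end{thm}

Its proof uses Garland's spectral method \cite{G}. The same method applies to multi-parameter complexes \cite{CF,F}, but it requires links that one can analyse. In order to reach other models, Shukla and Yogeshwaran \cite{SY} extended the global spectral bound of Aharoni, Berger and Meshulam \cite{ABM}. They deduced that the $k$th real cohomology of $\N(G(n,p))$ vanishes w.h.p. when $np^{k+2}-(k+1)\log n\to\infty$, improving a bound of Kahle \cite{K07}, and asked for the true threshold.

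Spectral methods also give no information on torsion. The integer vanishing threshold is known for the Linial--Meshulam complex \cite{HKP,LP,NP}, whose top faces are independent. For clique complexes and $k\ge2$, the best integer result known to us is Mehta's \cite{Me}, which requires $p\ge n^{-2/(4k-1)+\epsilon}$. Laws of large numbers for Betti numbers have likewise been proved for particular classes of models, for example in \cite{CF,Ka}.

Two theorems from other areas suggest that all such models can be treated together. Shelah and Spencer \cite{SS} proved that every first-order property of $G(n,n^{-\alpha})$ obeys a zero-one law when $\alpha$ is irrational. This does not apply to homology, since even connectivity is not first-order. The theory of FI-modules \cite{CEFN} shows that Betti numbers of locally defined complexes on the \emph{complete} graph are eventually polynomial in $n$; see also \cite{RW}. Our main result, Theorem \ref{t:main}, is an analogue of both. It covers every monotone local construction, with integer coefficients, and polynomials in $n$ are replaced by subgraph counts.

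Section \ref{s:notation} fixes notation. The general results are stated in Section \ref{s:general} and the applications in Section \ref{s:applications}. Section \ref{s:prelim} collects elementary facts, and Section \ref{s:proofs} contains the proofs.

\subsection{Notation}\label{s:notation}

Fix a nonempty finite set $J$ of positive integers and put $r=\max J$. All \emph{hypergraphs} are finite, possibly without vertices, and have edge sizes in $J$. Graphs are the case $J=\{2\}$. An \emph{embedding} $F\to G$ is an injection of vertex sets that takes edges to edges; it need not be induced. We write $F(G)$ for the set of embeddings, $e(F)$ for the number of edges and $F[U]$ for an induced subhypergraph. A \emph{count} is a finite rational linear combination of functions $G\mapsto|F(G)|$.

Let $G_n$ be the random hypergraph on $[n]$ in which, for $j\in J$, each $j$-set is an edge independently with probability $p_j=p_j(n)$. Fix positive rational numbers $(\alpha_j)_{j\in J}$. We use two ranges of probabilities, where $0<\eta<\min_j\alpha_j$:
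\begin{align*}
\text{the \emph{full range}:}&\quad n^{-\alpha_j}(\log n)^{3r}\le p_j\le1\ \text{ for all } j;\\
\text{the \emph{$\eta$-window}:}&\quad p_j=t\,n^{-\alpha_j}\ \text{ for all } j,\qquad (\log n)^{3r}\le t\le n^{\eta}.
\end{align*}
A statement holds \emph{throughout} a range if it holds for every choice of the functions $p_j(n)$ in that range. Abelian groups $H(G)$ are \emph{given by counts} on a range if there are a finite set $\mathcal Q$ of prime powers and counts $P_0$ and $(P_q)_{q\in\mathcal Q}$ such that, throughout the range, w.h.p.
\begin{equation}\label{e:counts}
H(G_n)\cong\bZ^{P_0(G_n)}\oplus\bigoplus_{q\in\mathcal Q}(\bZ/q)^{P_q(G_n)}.
\end{equation}

As in the work of Shelah and Spencer, the basic parameter of a hypergraph is
\[
\delta(F)=|V(F)|-\sum_{e\in E(F)}\alpha_{|e|}.
\]
Inside a fixed hypergraph $C$ we write $\delta(U)=\delta(C[U])$. A set $S\subseteq V(C)$ is \emph{closed} in $C$ if $\delta(U)\ge\delta(S)$ whenever $S\subseteq U\subseteq V(C)$.

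A \emph{local complex} $X$ assigns a finite simplicial complex $X(G)$ to each hypergraph $G$ and, functorially, an injective simplicial map $X(F)\to X(G)$ to each embedding $F\to G$. We require that for every $i$ there is a constant $d_i$ such that each $i$-simplex of each $X(G)$ comes from $X(G[U])$ for some $U$ with $|U|\le d_i$. A similar notion is used for percolation on infinite graphs in \cite{AMC}.

\begin{rmk}
Clique, neighborhood, box and matching complexes are local. So are the Vietoris--Rips complex of the graph metric at a fixed scale and, for fixed $T$, the simplicial model of $\mathrm{Hom}(T,G)$ whose vertices are the homomorphisms $T\to G$. Other choices of $J$ give the Linial--Meshulam complex and the lower and upper multi-parameter complexes.
\end{rmk}

We also need an algebraic version. Let $\Lambda$ be $\bZ$, $\bQ$ or $\bZ/m$. A \emph{presentation} has finitely many generators and relations. Each generator $x$ \emph{lives on} a hypergraph $A_x$. Each relation \emph{lives on} a hypergraph $C$ and is a finite formal sum $\rho=\sum_sc_s\,x_s(\iota_s)$, with $c_s\in\Lambda$ and $\iota_s\in A_{x_s}(C)$. The associated \emph{local module} $M$ is the functor
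\[
M(G)=\Big\langle\, x(\phi),\ \phi\in A_x(G)\ \Big|\ \psi_*\rho:=\sum_sc_s\,x_s(\psi\iota_s)=0,\ \psi\in C(G)\,\Big\rangle_\Lambda ,
\]
where $x$ and $\rho$ run over all generators and relations. We call $\psi_*\rho$ an \emph{instance} of $\rho$. Morphisms of local modules are natural transformations.

\subsection{Homology and subgraph counts}\label{s:general}

\begin{thm}\label{t:main}
For every local complex $X$, every $k\ge0$ and all positive rationals $(\alpha_j)$, there is $\eta>0$ such that the following hold in the $\eta$-window.
\begin{enumerate}
\item[(i)] The group $\tH_k(X(G))$ is given by counts. In particular, w.h.p. its torsion is killed by an integer that does not depend on $n$.
\item[(ii)] Either $\tH_k(X(G_n))=0$ w.h.p. throughout the window, or $\tH_k(X(G_n))\ne0$ w.h.p. throughout the window.
\item[(iii)] For every field $\bF$, either $\tH_k(X(G_n);\bF)=0$ w.h.p. throughout the window, or there are constants $a,b\ge0$ and $c>0$ such that, throughout the window,
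\[
\frac{\dim\tH_k(X(G_n);\bF)}{n^at^b}\longrightarrow c\quad\text{in probability.}
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{c:generic}
For every local complex $X$ on graphs and every $k\ge0$, there is an open dense set of $\beta\in(0,\infty)$ for which $\tH_k(X(G(n,n^{-\beta})))$ satisfies a formula \eqref{e:counts} w.h.p. and vanishes with probability tending to $0$ or to $1$. A dense $G_\delta$ set of exponents $\beta$ works for all $X$ and $k$ simultaneously.
\end{cor}

Some exponents must be excluded. For example, if $X(G)$ is the discrete set of triangles of $G$, then the zero-one law for $\tH_0$ fails at $\beta=1$. We do not know whether Corollary \ref{c:generic} holds for every irrational $\beta$, or even for almost every $\beta$. In this respect it is weaker than the Shelah--Spencer theorem.

Our second result gives an explicit condition under which one formula is valid all the way up to $p=1$. It allows a computation on a dense graph to be transferred to a sparse one. Call a presentation \emph{safe} if
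\begin{enumerate}
\item[(a)] for every generator $x$, every vertex subset of $A_x$ is closed in $A_x$; and
\item[(b)] every embedding $A_x\to C$ occurring in a relation is an isomorphism onto $C[S]$ for some closed set $S$.
\end{enumerate}
For graphs, (a) says that each $A_x$ has maximum degree at most $1/\alpha_2$.

\begin{thm}\label{t:transfer}
A local module over $\bZ$ with a safe presentation is given by counts on the full range. The counts involve only induced subhypergraphs of the $A_x$.
\end{thm}

Both theorems rest on the next one. Let $C$ be a hypergraph, $S\subseteq V(C)$, and $R$ an abelian group. An \emph{$R$-weighting of $S$} is a formal $R$-linear combination of embeddings $C[S]\to G_n$. For $S'\subseteq S$, its \emph{marginal} on $S'$ is its image under the linear map $\pi_{S'}:\phi\mapsto\phi|_{S'}$.

\begin{thm}\label{t:marginal}
Let $C$ be a hypergraph in which $\emptyset$ is closed. Throughout the full range, the following holds w.h.p. Let $R$ be any abelian group, let $S_1,\dots,S_m$ be closed, and let $z_i$ be an $R$-weighting of $S_i$. If $z_i$ and $z_j$ have the same marginal on $S_i\cap S_j$ for all $i,j$, then there is an $R$-weighting $z$ of $V(C)$ with $\pi_{S_i}z=z_i$ for all $i$.
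\end{thm}

Closedness is necessary. If $S$ is not closed, then in a small window most copies of $C[S]$ do not extend to $C$, so the conclusion already fails for $m=1$.

For complete hypergraphs, statements of this type go back to the work of Graver and Jurkat \cite{GJ} and Wilson \cite{W} on integral designs. Our proof constructs an integer analogue of the Hoeffding--Efron--Stein decomposition \cite{ES}. It uses random sampling in polymatroids \cite{Kar,CCV}, and it controls torsion by sprinkling and Hadamard's inequality, an idea of Hoffman, Kahle and Paquette \cite{HKP} that is also used in \cite{Me}. The inductive step moves the weight of an edge onto some of its vertices. This is related to the description of closed sets by orientations in model theory \cite{E}.

\subsection{Neighborhood complex of a random graph and other examples}\label{s:applications}

The first application determines the exponent in the problem of Shukla and Yogeshwaran.

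\begin{thm}\label{t:nbd}
Let $k\ge1$.
\begin{enumerate}
\item[(i)] If $p\ge n^{-2/(k+2)}\log^6n$, then w.h.p. $\tH_k(\N(G(n,p)))=0$.
\item[(ii)] If $p=n^{-\beta}$ with $\frac2{k+2}<\beta<\frac2{k+1}$, then w.h.p. this group has rank $(1+o(1))\,n^{2s}p^{s^2}/(s!)^2\to\infty$, where $s=\lfloor k/2\rfloor+1$.
\end{enumerate}
\end{thm}

\begin{rmk}
Part (i) contradicts \cite[Proposition 1.9]{SY}, which asserts nonvanishing for $\frac1{k+1}<\beta<\frac2{k+1}$. For $k\ge2$ it also contradicts \cite[Corollary 2.9]{K07}. Both statements are derived from \cite[Theorem 2.7]{K07}, which is false as stated. For triangles, that theorem says that $\N(H)$ retracts onto a circle if $H$ has a maximal clique $\{u_1,u_2,u_3\}$ for which there are no three further vertices $v_i$ with $v_i\sim u_j$ for all $i\ne j$. In the Kneser graph of $2$-subsets of $[6]$, the triangle $\{12,34,56\}$ satisfies this hypothesis, because each of its edges lies in just one triangle. Yet the neighborhood complex of this graph is simply connected by Lov\'asz's theorem \cite{L}. The proof in \cite{K07} overlooks that a common neighbor of $u_2$ and $u_3$ can be $u_1$ itself.
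\end{rmk}

For a hypergraph $G$, let $\Cl(G)$ consist of the vertex sets all of whose subsets with size in $J$ are edges. Then $\Cl(G_n)$ is the multi-parameter complex, for which rational vanishing was proved in \cite{CF,F}.

\begin{cor}\label{c:clique}
If $\sum_{j\in J}\binom{k+1}{j-1}\alpha_j\le1$, then $\tH_k(\Cl(G_n))=0$ w.h.p. throughout the full range. In particular, $\tH_k(\Cl(G(n,p)))=0$ w.h.p. for $p\ge n^{-1/(k+1)}\log^6n$.
\end{cor}

The complex $\Cl(G(n,n^{-\beta}))$ is w.h.p. simply connected if $\beta<1/3$ \cite[Theorem 3.4]{K09}, and w.h.p. collapses to dimension at most $k$ if $\beta>1/(k+1)$ \cite[Theorem 1.1]{Ma}. Hence, by the Hurewicz and Whitehead theorems, it is w.h.p. homotopy equivalent to a wedge of $k$-spheres when $k\ge3$ and $1/(k+1)<\beta<1/k$, as conjectured in \cite{K14}.

The last example shows the torsion terms of \eqref{e:counts} at work. It extends Wilson's diagonal form \cite{W} to sparse random graphs.

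\begin{cor}\label{c:wilson}
Let $1\le a<b$ and $p\ge n^{-2/(a+b-1)}\log^6n$. Let $f_i$ be the number of $i$-vertex cliques of $G(n,p)$, with $f_0=1$ and $f_{-1}=0$. Consider the map of free abelian groups that sends each $b$-clique to the sum of the $a$-cliques it contains. W.h.p. its cokernel is
\[
\bigoplus_{i=0}^a\Big(\bZ\big/\tbinom{b-i}{a-i}\Big)^{f_i-f_{i-1}}.
\]
\end{cor}

We have not tried to optimize the powers of $\log n$ in any of these results.

\section{Preliminaries}\label{s:prelim}

An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(n^{-K})$ for every fixed $K$. A \emph{binomial subset of density $s$} contains each element independently with probability $s$. For moment estimates on subgraph counts and for Janson's inequality, see \cite{JLR}.

The first lemma uses only the submodularity of $\delta$, so it also holds when the edges carry arbitrary positive weights.

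\begin{lem}\label{l:closed}
Let $A$ be closed in $C$. A subset of $A$ is closed in $C$ if and only if it is closed in $C[A]$. The intersection of two closed sets is closed.
\end{lem}

\begin{proof}
For every $U$ we have $\delta(U\cap A)\le\delta(U)+\delta(A)-\delta(U\cup A)\le\delta(U)$. This gives the first assertion. If $B$ is also closed and $U\supseteq A\cap B$, then $\delta(U)\ge\delta(U\cap A)\ge\delta(U\cap A\cap B)=\delta(A\cap B)$.
\end{proof}

Direct sums of local modules are local. The cokernel of a morphism $f:M\to N$ is local with the same generators as $N$: for each generator $x$ of $M$, add a relation on $A_x$ representing $f(x(\mathrm{id}))$.

\begin{lem}\label{l:chains}
If $X$ is a local complex, then the augmented chain groups $\mathsf C_i(X(G);\Lambda)$ are local modules and the boundary maps are morphisms.
\end{lem}

\begin{proof}
For $i=-1$ use one generator on the empty hypergraph. For $i\ge0$ take a generator $x_{A,\sigma}$ for each isomorphism type $A$ with at most $d_i$ vertices and each oriented $i$-simplex $\sigma$ of $X(A)$. The chain group is obtained by imposing $x_{A,\sigma}(\phi)=\pm x_{A',\sigma'}(\phi')$ whenever $\phi_*\sigma=\pm\phi'_*\sigma'$ in $X(G)$. By injectivity, such a coincidence already holds in $X(G[U])$, where $U$ is the union of the images of $\phi$ and $\phi'$. Since $|U|\le2d_i$, finitely many relations suffice. The boundary maps are natural.
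\end{proof}

\begin{lem}\label{l:kernel}
Let $f:M\to N$ be a morphism of local modules over $\bZ$, with every $N(G)$ free. If $M$, $N$ and $\coker f$ are given by counts on a range, then so is $\ker f$, using linear combinations of the same counts.
\end{lem}

\begin{proof}
The kernel has the same torsion as $M$, and its rank is $\rk M-\rk N+\rk\coker f$.
\end{proof}

The last lemma is a form of the sampling principle of \cite{Kar,CCV}. It lets us replace a highly correlated spanning set by an independent sample.

\begin{lem}\label{l:sample}
Let $(Q_\gamma)_{\gamma\in I}$ be a finite family of subgroups of a finitely generated abelian group $Q$, and put $Q(\Gamma)=\sum_{\gamma\in\Gamma}Q_\gamma$. Suppose that some random set $K\subseteq I$ always satisfies $Q(K)=Q$, and that $\bP(\gamma\in K)\le s\le1$ for all $\gamma$. If $\Gamma\subseteq I$ is binomial of density $s$, then
\[
\bE\rk\big(Q/Q(\Gamma)\big)\le\tfrac12\rk Q.
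\]
If $Q$ is finite, the same holds with $\log_2|\cdot|$ in place of the rank.
\end{lem}

\begin{proof}
Let $g(\Gamma)$ be $\rk Q(\Gamma)$ or $\log_2|Q(\Gamma)|$. This function is monotone and submodular. Put $g_\gamma(\Gamma)=g(\Gamma\cup\{\gamma\})-g(\Gamma\setminus\{\gamma\})\ge0$. Submodularity gives
\[
g(I)-g(\Gamma)\le\sum_{\gamma\in K}g_\gamma(\Gamma),\qquad \sum_{\gamma\in\Gamma}g_\gamma(\Gamma)\le g(\Gamma).
\]
Take $K$ independent of $\Gamma$. Since $g_\gamma(\Gamma)$ is independent of the event $\gamma\in\Gamma$, we get
\[
g(I)-\bE g(\Gamma)\le s\sum_{\gamma\in I}\bE g_\gamma(\Gamma)=\bE\sum_{\gamma\in\Gamma}g_\gamma(\Gamma)\le\bE g(\Gamma).\qedhere
\]
\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{Proofs of the results in Section \ref{s:general}}

We first prove Theorem \ref{t:marginal} in a partite model. For the induction we let $C$ have any finite list of nonempty edges, with repetitions allowed, and we give each edge $e$ its own weight $a_e>0$. Thus $\delta(U)=|U|-\sum_{e\subseteq U}a_e$.

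Fix $0<c\le1$. For each vertex $x$ of $C$ let $V_x$ be a set with $cn\le|V_x|\le n$, and put $V_U=\prod_{x\in U}V_x$. Choose independent binomial subsets $G_e\subseteq V_e$ of densities
\[
p_e\ge c\,n^{-a_e}(\log n)^{3|e|}.
\]
Let $\Omega_U$ be the set of $\phi\in V_U$ with $\phi|_e\in G_e$ for every edge $e\subseteq U$, and put $\Omega=\Omega_{V(C)}$.

A \emph{down-set} $\cD$ is a family of closed sets that contains every closed subset of each of its members. A family $(z_B)_{B\in\cD}$ with $z_B\in\bZ[\Omega_B]$ is \emph{compatible} if $\pi_{B'}z_B=z_{B'}$ whenever $B'\subseteq B$. We call $\cD$ \emph{solvable} if every compatible family is the family of marginals of some $z\in\bZ[\Omega]$. For closed $A$, let $Z_A$ be the group of elements of $\bZ[\Omega_A]$ with zero marginal on every closed proper subset of $A$.

\begin{prop}\label{p:partite}
Suppose that $\emptyset$ is closed in $C$. Then w.o.p. every down-set is solvable, uniformly in the sets $V_x$ and the densities $p_e$. Consequently, w.o.p.:
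\begin{enumerate}
\item[$(*)$] for every closed $A$ and $z\in Z_A$ there is $\tilde z\in\bZ[\Omega]$ with $\pi_A\tilde z=z$ and with $\pi_B\tilde z=0$ for all closed $B\not\supseteq A$.
\end{enumerate}
\end{prop}

\begin{proof}
Property $(*)$ follows from solvability of the down-set consisting of $A$ and all closed $B\not\supseteq A$. We prove that $\cD$ is w.o.p. solvable, for all $c$ at once, by an outer induction on $\sum_e|e|$ and an inner induction on $|\cD|$. The empty down-set is solvable.

Let $A$ be a maximal member of $\cD$ and put $\cD'=\cD\setminus\{A\}$. No member of $\cD'$ contains $A$. Since $\cD'$ is w.o.p. solvable, it suffices to show that w.o.p. every $z\in Z_A$ is the marginal of an element of $\bZ[\Omega]$ whose marginals on $\cD'$ vanish.

\smallskip
\emph{Case 1: no edge meets both $A$ and $D=V(C)\setminus A$.} Every $U\subseteq D$ has $\delta(U)\ge0$. So if $U$ contains an edge, then $\bE|\Omega_U|\ge c'\log^3n$ for a constant $c'>0$. If $D$ contains no edge then $\Omega_D\neq\emptyset$. Otherwise Janson's inequality \cite[Theorem 2.18]{JLR} gives
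\[
\bP(\Omega_D=\emptyset)\le\exp\Big(-\Big(\sum_U\frac1{\bE|\Omega_U|}\Big)^{-1}\Big),
\]
where the sum is over the sets $U\subseteq D$ that contain an edge. So w.o.p. there is $\psi\in\Omega_D$. The element $z\otimes\psi\in\bZ[\Omega]$ has marginal $z$ on $A$. Its marginal on $B\in\cD'$ is $\pi_{A\cap B}z\otimes\psi|_{B\cap D}$. This is zero, because $A\cap B$ is a closed proper subset of $A$.

\smallskip
\emph{Case 2: some edge $e$ meets both $A$ and its complement.} Expose $G_f$ for all other edges $f$. For $\Gamma\subseteq V_e$, let $\Omega(\Gamma)$ be the set $\Omega$ obtained when $G_e=\Gamma$. Let $\cD_1$ consist of the members of $\cD$ that contain $e$, and put $\cD_0=\cD\setminus\cD_1$. Then $A\in\cD_0$, and $\Omega_B$ does not depend on $\Gamma$ for $B\in\cD_0$. Define
\[
W(\Gamma)=\big\{(\pi_Bz)_{B\in\cD_0}\ :\ z\in\bZ[\Omega(\Gamma)],\ \pi_Bz=0\text{ for all }B\in\cD_1\big\}\subseteq\bigoplus_{B\in\cD_0}\bZ[\Omega_B].
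\]
Split such a $z$ according to the value of $\phi|_e$. Each piece still has zero marginals on $\cD_1$, because the members of $\cD_1$ contain $e$. Hence
\begin{equation}\label{e:additive}
W(\Gamma)=\sum_{\gamma\in\Gamma}W(\{\gamma\}).
\end{equation}
Regard $Z_A$ as a subgroup of the summand indexed by $A$. We must show that w.o.p. $Z_A\subseteq W(G_e)$.

Write $G_e=\Gamma_1\cup\Gamma_2$, where $\Gamma_1$ and $\Gamma_2$ are independent binomial sets of density at least $p_e/2$. Put $e'=e\setminus A$ and $s=n^{-a_e}(\log n)^{3|e'|}$. Let $Y\subseteq V_{e'}$ be an auxiliary independent binomial set of density $s$, and put $\Gamma_Y=V_{e\cap A}\times Y$. We use two claims, which are proved below.

\begin{claim}\label{c:one}
W.o.p. $W(V_e)\subseteq W(\Gamma_1)+Z_A$.
\end{claim}

\begin{claim}\label{c:two}
W.o.p. $Z_A\subseteq W(\Gamma_Y)$.
\end{claim}

By Markov's inequality, w.o.p. the sets $G_f$ and $\Gamma_1$ are such that the first inclusion holds and the second holds with probability at least $1/2$ over $Y$. Fix such sets. In particular $Z_A\subseteq W(V_e)$, so it is enough to prove that w.o.p. $W(G_e)=W(V_e)$.

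Let $Q=W(V_e)/W(\Gamma_1)$ and let $Q_\gamma$ be the image of $W(\{\gamma\})$. Let $K$ be $\Gamma_Y$ conditioned on the second inclusion. By \eqref{e:additive} we have $Q(K)=Q$, and $\bP(\gamma\in K)\le2s$ for every $\gamma$. So Lemma \ref{l:sample} applies, with density $2s$, to $Q$ and to each of its quotients. Put $u=\lceil\log^2n\rceil$. Since $|e'|<|e|$, we have $4us\le p_e/2$ for large $n$. We may therefore assume that $\Gamma_2$ contains $2u$ independent binomial sets of density $2s$.

Let $\Gamma$ be the union of $\Gamma_1$ and the first $u$ of these sets. The expected rank of $W(V_e)/W(\Gamma)$ is at most $2^{-u}n^{O(1)}$, so w.o.p. this group is finite. By the definition of $W(\Gamma)$, it embeds in the cokernel of the marginal map
\[
\bZ[\Omega(\Gamma)]\longrightarrow\bigoplus_{B\in\cD}\bZ[\Omega_B].
\]
The matrix of this map has some rank $\rho\le n^{O(1)}$, and each column consists of $|\cD|$ ones and otherwise zeros. The order of the torsion of its cokernel is the greatest common divisor of its $\rho\times\rho$ minors. By Hadamard's inequality this is at most $|\cD|^{\rho/2}$. Thus $\log_2|W(V_e)/W(\Gamma)|\le n^{O(1)}$. The remaining $u$ sets multiply the expectation of this logarithm by at most $2^{-u}$. Hence w.o.p. the final quotient is trivial.
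\end{proof}

\begin{proof}[Proof of Claim \ref{c:one}]
By the inner induction, with $c/2$ in place of $c$, w.o.p. $\cD'$ is solvable when $G_e=\Gamma_1$. Let $w\in W(V_e)$. Extend $w$ by zero on $\cD_1$ and omit the coordinate $A$. The result is a compatible family on $\cD'$, and it is also such a family when $G_e=\Gamma_1$, since its entries on $\cD_1$ are zero. So some $w'\in W(\Gamma_1)$ agrees with $w$ outside the coordinate $A$. All closed proper subsets of $A$ lie in $\cD_0\setminus\{A\}$, and therefore $w-w'\in Z_A$.
\end{proof}

\begin{proof}[Proof of Claim \ref{c:two}]
Form $C'$ from $C$ by replacing $e$ with $e'$, of the same weight. The partite model of $C'$ with $G_{e'}=Y$ has $\Omega(\Gamma_Y)$ as its set of copies. The function $\delta'$ of $C'$ satisfies $\delta'(U)\le\delta(U)$, with equality if $U\supseteq e\cap A$ or $U\subseteq A$. Hence $A$ is closed in $C'$. By Lemma \ref{l:closed}, it has the same closed subsets in $C'$ as in $C$. In particular $\emptyset$ is closed in $C'$ and $Z_A$ is unchanged. By the outer induction, w.o.p. $(*)$ holds for $C'$.

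It remains to show that each $B\in\cD'$ is contained in a set $B'\not\supseteq A$ that is closed in $C'$. If $B\supseteq e\cap A$, take $B'=B$. Otherwise let $B'$ minimize $\delta'$ among the supersets of $B$ that do not contain $e\cap A$. If $U\supseteq B'$ does contain $e\cap A$, then
\[
\delta'(U)=\delta(U)\ge\delta(B)\ge\delta'(B)\ge\delta'(B').
\]
So $B'$ is closed in $C'$, and it does not contain $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:marginal}]
Now let $\Omega_U$ be the set of all embeddings $C[U]\to G_n$, and define $Z_A$ as before. We first show that $(*)$ holds w.o.p. in this setting.

We may assume that $h=|V(C)|\ge1$. Choose disjoint sets $R^j_x\subseteq[n]$ of size $\lfloor n/(h(h+1))\rfloor$, for $0\le j\le h$ and $x\in V(C)$, and put $R^j=\bigcup_xR^j_x$. For $B\subseteq V(C)$ and an injection $\psi:B\to[n]\setminus R^j$, consider the disjoint parts $V_x=R^j_x\cup\{\psi(x)\}$ for $x\in B$ and $V_x=R^j_x$ for $x\notin B$. The edges of $G_n$ define a partite model on these parts, which we call the model $(j,\psi)$. There are $n^{O(1)}$ such models, so w.o.p. all of them satisfy $(*)$.

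Fix $j$. For each closed $B$ and each $\psi\in\Omega_B$ avoiding $R^j$, we construct an integer combination $\tau^j_B(\psi)$ of copies of $C$ in the model $(j,\psi)$ such that
\begin{equation}\label{e:tau}
\pi_{B'}\tau^j_B(\psi)=0\ \text{ for closed }B'\not\supseteq B,
\qquad
\sum_{B'\subseteq B\text{ closed}}\pi_B\tau^j_{B'}(\psi|_{B'})=\psi.
\end{equation}
Suppose this has been done for all closed proper subsets of $B$. The element $\psi-\sum_{B'\subsetneq B}\pi_B\tau^j_{B'}(\psi|_{B'})$ is supported in the model $(j,\psi)$. By \eqref{e:tau} for the smaller sets, it has zero marginal on every closed proper subset of $B$. Let $\tau^j_B(\psi)$ be its lift given by $(*)$.

Fix a closed set $A$, and let $L\subseteq Z_A$ be the subgroup of elements that have a lift as in $(*)$. Define an endomorphism $\Theta_j$ of $\bZ[\Omega_A]$ by
\[
\Theta_j\phi=\phi-\sum_{\substack{B\subsetneq A\text{ closed}\\ \phi(B)\cap R^j=\emptyset}}\pi_A\tau^j_B(\phi|_B).
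\]
It has three properties.
\begin{itemize}
\item It fixes $Z_A$ pointwise, since the term indexed by $B$ factors through $\pi_B$.
\item If $\phi$ avoids $R^j$, then $\Theta_j\phi=\pi_A\tau^j_A(\phi)\in L$.
\item If $\phi$ avoids $R^i$ with $i\ne j$, then $\Theta_j\phi$ is a combination of embeddings avoiding $R^i$, since their images lie in $R^j\cup\phi(A)$.
\end{itemize}
Every $\phi\in\Omega_A$ avoids one of the $h+1$ sets $R^j$. It follows that $\Theta_h\cdots\Theta_0$ maps $\bZ[\Omega_A]$ into $L$. This map also fixes $Z_A$, so $L=Z_A$. This proves $(*)$.

Since $Z_A$ is free, the lifts in $(*)$ can be chosen to form a homomorphism $\sigma_A:Z_A\to\bZ[\Omega]$. For closed $S$ consider
\begin{equation}\label{e:decomp}
\bigoplus_{A\subseteq S\text{ closed}}Z_A\longrightarrow\bZ[\Omega_S],\qquad(y_A)\longmapsto\sum_A\pi_S\sigma_Ay_A.
\end{equation}
This map is injective: if $A$ is minimal with $y_A\ne0$, then the image has marginal $y_A$ on $A$. To see that it is surjective, list the closed subsets of $S$ by increasing size. If the marginals of $z$ vanish on all sets before $A$, then $\pi_Az\in Z_A$, and the marginals of $z-\pi_S\sigma_A\pi_Az$ vanish on those sets and on $A$. The list ends with $S$, so this procedure reduces any $z$ to zero.

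Under the isomorphisms \eqref{e:decomp}, the marginal maps between closed sets become coordinate projections. This remains true after tensoring with $R$. Since $S_i\cap S_j$ is closed, the hypothesis says that $z_i$ and $z_j$ have the same $A$-coordinate for every closed $A\subseteq S_i\cap S_j$. Let $z$ have these coordinates, and coordinate zero at every $A$ contained in no $S_i$.
\end{proof}

We now turn to local modules, which we treat by an induction on the following ordering. Call $F$ \emph{present} if $\emptyset$ is closed in $F$, and \emph{absent} otherwise. The \emph{level} of a present $F$ is the pair $(\delta(F),e(F))$, and pairs are ordered lexicographically. Absent hypergraphs have level $-\infty$. The level of a local module, with a given presentation, is the largest level of the hypergraphs on which its generators live. It is $-\infty$ if there are no generators.

\begin{lem}\label{l:levels}
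\begin{enumerate}
\item[(a)] The levels are well ordered. Each level $\lambda\ne-\infty$ contains finitely many isomorphism types, and every embedding between hypergraphs of level $\lambda$ is an isomorphism.
\item[(b)] Given finitely many hypergraphs, the following hold for them throughout a sufficiently small window. If $F$ is absent, then w.h.p. $F(G_n)=\emptyset$. If $F$ has level $(a,b)$ and $F'$ has smaller level, then $|F(G_n)|/(n^at^b)\to1$ and $|F'(G_n)|/(n^at^b)\to0$ in probability.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The $\alpha_j$ are rational, so the values of $\delta$ on present hypergraphs are nonnegative multiples of a fixed positive number. The pair $(\delta(F),e(F))$ bounds $|V(F)|$. An embedding between hypergraphs of the same level is bijective on edges, and equality of $\delta$ then makes it bijective on vertices.

(b) We have $\bE|F(G_n)|\sim n^{\delta(F)}t^{e(F)}$. If $F$ is absent and $\eta$ is small, this expectation tends to $0$ for some subhypergraph of $F$. If $F$ is present, it tends to infinity for every nonempty subhypergraph, and the second moment method gives concentration. Finally, if $(a',b')<(a,b)$ and $\eta$ is small, then $n^{a'}t^{b'}=o(n^at^b)$.
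\end{proof}

The next two lemmas form the inductive step. The first uses Theorem \ref{t:marginal} to remove relations of high level. The second is deterministic and removes the generators of highest level.

\begin{lem}\label{l:split}
Let $M$ have level at most $\lambda\ne-\infty$. There is a morphism of local modules $M\to\widetilde M$ such that all generators and relations of $\widetilde M$ live on hypergraphs of level at most $\lambda$, the cokernel $M''$ has level less than $\lambda$, and $M(G_n)\to\widetilde M(G_n)$ is w.h.p. injective throughout the full range.
\end{lem}

\begin{proof}
Keep all generators, and keep the relations that live on absent hypergraphs. Let $\rho$ be a relation on a present hypergraph $C$. Consider a term $x(\iota)$ of $\rho$ and let $S$ be the image of $\iota$. If $S$ is closed, assign $S$ to this term. Otherwise assign to it a superset of $S$ that minimizes $\delta$. In both cases the assigned set is closed and induces a hypergraph whose level is at most that of $A_x$.

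Let $S_1,\dots,S_m$ be the distinct assigned sets, and write $\rho=\rho_1+\dots+\rho_m$ accordingly. For $i<j$ add a new generator $y_{ij}$ on $C[S_i\cap S_j]$. Replace $\rho$ by the $m$ relations
\begin{equation}\label{e:split}
\rho_i+\sum_{j>i}y_{ij}-\sum_{j<i}y_{ji}\qquad\text{on }C[S_i],
\end{equation}
where each $y$ is evaluated at the inclusion map. Doing this for every such $\rho$, with separate new generators, defines $\widetilde M$. The relations \eqref{e:split} add up to $\rho$ in $C$, so there is a morphism $M\to\widetilde M$ that fixes the old generators.

Its cokernel is generated by the $y_{ij}$. The set $S_i\cap S_j$ is closed and is a proper subset of one of the two sets, say $S_i$. So neither its value of $\delta$ nor its number of edges exceeds that of $S_i$. By Lemma \ref{l:levels}(a), its level is strictly smaller than that of $S_i$, and hence smaller than $\lambda$.

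For injectivity, suppose that a combination $v$ of the old symbols $x(\phi)$ equals a combination of instances of the relations of $\widetilde M$ in $G_n$. For a given $\rho$, the coefficients of the instances of the $i$th relation in \eqref{e:split} form a $\Lambda$-weighting $z_i$ of $S_i$. The symbols $y_{ij}(\cdot)$ must cancel, so $z_i$ and $z_j$ have the same marginal on $S_i\cap S_j$. By Theorem \ref{t:marginal}, the $z_i$ are the marginals of one weighting $z$ of $V(C)$. Their total contribution to $v$ is then $\sum_\psi z(\psi)\,\psi_*\rho$. Hence $v=0$ in $M(G_n)$.
\end{proof}

For the second lemma, let $M$ have level at most $\lambda\neq-\infty$, and let $\cA$ be a set of representatives of the hypergraphs of level $\lambda$. We may assume that every generator or relation of level $\lambda$ lives on a member of $\cA$. Call these generators \emph{top} generators. Let $\cE$ be a finite set of hypergraphs of level less than $\lambda$. An embedding $A\to G$ with $A\in\cA$ is \emph{exceptional} if it factors through a member of $\cE$. We use the following notation.
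\begin{itemize}
\item $L_A(G)$ is the free $\Lambda$-module on the exceptional embeddings $A\to G$.
\item $\Phi_A(G)$ is a set of representatives of the $\Aut(A)$-orbits of the other embeddings $A\to G$.
\item $M'(G)\subseteq M(G)$ is spanned by those $x(\phi)$ for which $x$ is not top or $\phi$ is exceptional.
\end{itemize}

\begin{lem}\label{l:top}
Suppose that every relation containing a top generator lives on a member of $\cA\cup\cE$. Then $L_A$ and $M'$ are local modules of level less than $\lambda$. With $W_A=M(A)/M'(A)$, the maps $\phi_*$ induce, for every $G$, an isomorphism
\begin{equation}\label{e:top}
\bigoplus_{A\in\cA}\ \bigoplus_{\phi\in\Phi_A(G)}W_A\ \cong\ M(G)/M'(G).
\end{equation}
\end{lem}

\begin{proof}
To present $L_A$, take a generator $w_\epsilon$ on $B$ for each $B\in\cE$ and each embedding $\epsilon:A\to B$. Impose $w_\epsilon(\psi)=w_{\epsilon'}(\psi')$ whenever $\psi\epsilon=\psi'\epsilon'$. Each such coincidence involves a bounded number of vertices, so finitely many relations suffice.

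Let $T(G)$ be the free module on all symbols $x(\phi)$, and let $T'(G)$ be spanned by the symbols in the definition of $M'(G)$. Then $T'$ is the direct sum of the free modules of the generators that are not top and of one copy of $L_{A_x}$ for each top generator $x$. So $T'$ is local of level less than $\lambda$. The only embeddings of members of $\cA$ into $A$ are the automorphisms of $A$, and none of them is exceptional. Therefore
\begin{equation}\label{e:free}
T(G)/T'(G)\cong\bigoplus_{A\in\cA}\ \bigoplus_{\phi\in\Phi_A(G)}T(A)/T'(A).
\end{equation}

Let $R_A\subseteq T(A)$ be spanned by the instances in $A$ of the relations that live on $A$. An instance of a relation in $G$ lies in $T'(G)$, unless the relation lives on some $A\in\cA$ and is evaluated at an embedding that is not exceptional. These remaining instances span $\sum_A\sum_{\phi\in\Phi_A(G)}\phi_*R_A$. Hence $M(G)/M'(G)$ is the direct sum, over the pairs $(A,\phi)$, of the modules $T(A)/(T'(A)+R_A)$. Taking $G=A$ identifies this module with $W_A$. This proves \eqref{e:top}.

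By \eqref{e:free}, a sum $\sum\phi_*r_\phi$ with $r_\phi\in R_A$ lies in $T'(G)$ only if every $r_\phi$ lies in $T'(A)$. So the kernel of $T'(G)\to M'(G)$ is spanned by the images, under all embeddings into $G$, of
\begin{enumerate}
\item[(1)] the relations that do not live on a member of $\cA$;
\item[(2)] the modules $\epsilon_*R_A\subseteq T'(B)$, for $B\in\cE$ and $\epsilon:A\to B$;
\item[(3)] the modules $R_A\cap T'(A)$.
\end{enumerate}
These modules are finitely generated because $\Lambda$ is Noetherian. Thus $M'$ is obtained from $T'$ by adding finitely many relations.
\end{proof}

Let $\ell$ denote the rank if $\Lambda$ is $\bZ$ or $\bQ$, and the length if $\Lambda=\bZ/m$. It is additive in short exact sequences.

\begin{prop}\label{p:formula}
For every local module $M$ there is a count $P$ such that $\ell(M(G_n))=P(G_n)$ w.h.p. throughout some window. If $\Lambda=\bZ$, then $M$ is given by counts on some window.
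\end{prop}

\begin{proof}
We use induction on the level $\lambda$ of $M$. For $\Lambda=\bZ$ we prove at the same time that some fixed positive integer w.h.p. kills the torsion of $M(G_n)$. If $\lambda=-\infty$, then $M(G_n)=0$ w.h.p. in a small window.

Otherwise apply Lemma \ref{l:split}. Then apply Lemma \ref{l:top} to $\widetilde M$, with $\cE$ the set of all hypergraphs of level less than $\lambda$ in its presentation. W.h.p., at $G=G_n$,
\begin{equation}\label{e:recursion}
\ell(M(G))=\ell(\widetilde M'(G))-\ell(M''(G))+\sum_{A\in\cA}\frac{\ell(W_A)}{|\Aut(A)|}\Big(|A(G)|-\frac{\ell(L_A(G))}{\ell(\Lambda)}\Big).
\end{equation}
The finitely many modules $\widetilde M'$, $M''$ and $L_A$ have level less than $\lambda$. By induction, the right side is w.h.p. equal to a count throughout the smallest of their windows. Suppose that $m_1$ kills the torsion of $\widetilde M'(G_n)$ and $m_2$ kills the torsion of every $W_A$. Then, by \eqref{e:top}, $m_1m_2$ kills the torsion of $\widetilde M(G_n)$ and hence of its subgroup $M(G_n)$. This completes the induction.

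Now let $\Lambda=\bZ$. For a prime $q$, let $\ell_i$ be the length of $M(G_n)/q^iM(G_n)$. The multiplicity of $\bZ/q^i$ in $M(G_n)$ is $2\ell_i-\ell_{i-1}-\ell_{i+1}$. For $i\ge1$, the functor $M/q^iM$ is a local module over $\bZ/q^i$ with the same presentation as $M$, so $\ell_i$ is w.h.p. equal to a count. By the torsion bound, only finitely many prime powers have to be considered. So one window serves for all of them.
\end{proof}

\begin{prop}\label{p:dichotomy}
Let $f:M\to N$ be a morphism of local modules. In some window, either $\ker f(G_n)=0$ w.h.p. throughout, or $\ker f(G_n)\ne0$ w.h.p. throughout. In the second case, if $\Lambda$ is a field, there are $a,b\ge0$ and $c>0$ with $\dim\ker f(G_n)/(n^at^b)\to c$ in probability throughout the window.
\end{prop}

\begin{proof}
We use induction on the larger level $\lambda$ of $M$ and $N$. The case $\lambda=-\infty$ is clear, so let $\lambda=(a,b)$.

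Take $i:M\to\widetilde M$ from Lemma \ref{l:split}. Let $N_1$ be the cokernel of $(i,-f):M\to\widetilde M\oplus N$. It has level at most $\lambda$, and the kernel of $\widetilde M\to N_1$ is $i(\ker f)$. Take $N_1\to\widetilde N_1$ from Lemma \ref{l:split}. W.h.p., at $G_n$, the composite $\widetilde M\to\widetilde N_1$ has kernel isomorphic to $\ker f$. We may therefore assume that all generators and relations of $M$ and $N$ live on hypergraphs of level at most $\lambda$.

Apply Lemma \ref{l:top} to both modules, with $\cE$ the set of all hypergraphs of level less than $\lambda$ in either presentation. Then $M'(G)$ is the sum of the images of $M(B)$ under all embeddings $B\to G$ with $B\in\cE$, and likewise for $N'$. So $f$ restricts to a morphism $f':M'\to N'$. Let $U_A$ be the kernel of the induced map $M(A)/M'(A)\to N(A)/N'(A)$. The snake lemma and \eqref{e:top} give an exact sequence
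\[
0\to\ker f'(G)\to\ker f(G)\to\bigoplus_{A\in\cA}U_A^{\,|\Phi_A(G)|}\to\coker f'(G).
\]
If every $U_A$ is zero, then $\ker f=\ker f'$ and the induction hypothesis applies.

Suppose that some $U_A$ is nonzero. By Lemma \ref{l:levels}(b), in a small window $|\Phi_A(G_n)|/(n^at^b)\to1/|\Aut(A)|$ in probability. Also $M'(G_n)$ and $N'(G_n)$ are w.h.p. generated by $o(n^at^b)$ elements. The same bound holds for their subquotients, because $\Lambda$ is a principal ideal ring. The direct sum above needs at least $|\Phi_A(G_n)|$ generators, so w.h.p. it does not embed in $\coker f'(G_n)$. Hence $\ker f(G_n)\ne0$ w.h.p. If $\Lambda$ is a field, the exact sequence gives the stated limit with $c=\sum_A\dim U_A/|\Aut(A)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Lemma \ref{l:chains}, $\tH_k(X(G);\Lambda)$ is the kernel of the morphism of local modules
\begin{equation}\label{e:homology}
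\partial:\mathsf C_k/\partial\mathsf C_{k+1}\longrightarrow\mathsf C_{k-1}.
\end{equation}
Part (i) follows from Proposition \ref{p:formula} and Lemma \ref{l:kernel}. Proposition \ref{p:dichotomy} gives (ii), and it gives (iii) for any one prime field. Betti numbers depend only on the characteristic of the field. By (i) in degrees $k$ and $k-1$ (the group $\tH_{-1}$ is always free) and the universal coefficient theorem, they w.h.p. agree with the rational Betti number outside a fixed finite set of characteristics. So one window serves for all fields.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:generic}]
For each rational $\alpha>0$ take $\eta(\alpha)$ from Theorem \ref{t:main}. If $\alpha-\eta(\alpha)<\beta<\alpha$, then $p=n^{-\beta}$ lies in the window for large $n$. The union of these intervals is open and dense in $(0,\infty)$. The pair $(X,k)$ enters only through the morphism \eqref{e:homology}, which is specified by finitely many hypergraphs, embeddings and integers. There are countably many such morphisms, so Baire's theorem gives the last assertion.
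\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transfer}]
Let $\mathcal F$ be the class of hypergraphs isomorphic to induced subhypergraphs of the $A_x$. Every vertex subset of a member of $\mathcal F$ is closed in it. We repeat the induction of Proposition \ref{p:formula} within the class of safe presentations whose generators live on members of $\mathcal F$.

Discard relations with no terms. By Lemma \ref{l:closed}, the others live on present hypergraphs. In Lemma \ref{l:split}, each term is now assigned its own image. Hence the generators and relations of $\widetilde M$ and $M''$ live on members of $\mathcal F$, and all embeddings in their relations are induced. In particular, these presentations are safe. Moreover, a relation of $\widetilde M$ that contains a top generator $x$ lives on a copy of $A_x$. So Lemma \ref{l:top} applies with $\cE=\emptyset$. Then $L_A=0$, and the relations (1) and (3) of $\widetilde M'$ again live on members of $\mathcal F$ and involve only induced embeddings.

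Thus the recursion \eqref{e:recursion} stays within the class and involves only members of $\mathcal F$. No absent hypergraph appears, so the recursion ends with modules that have no generators. Its only probabilistic input is Theorem \ref{t:marginal}, which holds throughout the full range. The same is true of the torsion bound and of the modules $M/q^iM$.
\end{proof}

\subsection{Proofs of the results in Section \ref{s:applications}}

The chain groups of $\N(G)$ do not have safe presentations near the threshold. We therefore first express the homology in terms of nearly balanced complete bipartite subgraphs.

For $a,b\ge0$, let $D_{a,b}$ be the free abelian group on the pairs $(S,T)$ of faces of $\N(G)$ such that $|S|=a$, $|T|=b$ and every vertex of $S$ is adjacent to every vertex of $T$. The empty face is allowed, and faces are oriented with the usual sign rule. Put $D_{a,b}=0$ if an index is negative. The simplicial boundaries in $S$ and in $T$ give commuting differentials $\partial_1$ and $\partial_2$. Define subquotients of $D_{a,b}$ by
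\[
E_{a,b}=\frac{\ker\partial_1\cap\ker\partial_2}{\partial_1\partial_2D_{a+1,b+1}},
\qquad
E'_{a,b}=\frac{\ker\partial_1\partial_2}{\partial_1D_{a+1,b}+\partial_2D_{a,b+1}}.
\]

\begin{lem}\label{l:zigzag}
For $k\ge0$, the group $\tH_k(\N(G))$ is isomorphic to $E_{a,b}$ whenever $a+b=k+1$, and to $E'_{a,b}$ whenever $a+b=k+2$ and $a,b\ge1$.
\end{lem}

\begin{proof}
For $a\ge1$, the complex $(D_{a,\bullet},\partial_2)$ is the direct sum, over faces $S$ of size $a$, of the augmented chain complexes of the simplices on the common neighborhoods of the sets $S$. These neighborhoods are nonempty, so the complex is exact. In particular $\partial_2D_{k+2,1}=D_{k+2,0}$, which gives $E_{k+1,0}=\tH_k(\N(G))$.

Let $a,b\ge1$. The map $\partial_2$ induces a map $E'_{a,b}\to E_{a,b-1}$, and exactness shows that it is onto. If $\partial_2u=\partial_1\partial_2w$, then $u-\partial_1w\in\ker\partial_2=\partial_2D_{a,b+1}$, so it is also injective. By symmetry $E'_{a,b}\cong E_{a-1,b}$. These isomorphisms connect all the groups in the statement.
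\end{proof}

\begin{proof}[Proof of Theorem \ref{t:nbd}]
(i) Put $\alpha_2=2/(k+2)$, $a=\lceil(k+1)/2\rceil$ and $b=\lfloor(k+1)/2\rfloor$. Let $M_{i,j}$ be the local module with one generator $x$ on $K_{i,j}$ and the relations $x(\sigma)=\operatorname{sgn}(\sigma)\,x(\mathrm{id})$, where $\sigma$ permutes each side. It is free and contains $D_{i,j}$, with equality if $i,j\ge1$. Since $a,b\ge1$, Lemma \ref{l:zigzag} identifies $\tH_k(\N(G))$ with the kernel of
\[
(\partial_1,\partial_2):\ M_{a,b}/\partial_1\partial_2M_{a+1,b+1}\longrightarrow M_{a-1,b}\oplus M_{a,b-1}.
\]

We check that the source, the target and the cokernel have safe presentations. All embeddings in the relations are induced. The graph $K_{a,b}$ has maximum degree $a\le1/\alpha_2$, so all its vertex subsets are closed. It remains to check that $K_{a,b}$ is closed in $K_{a+1,b+1}$. Adding one or both of the missing vertices changes $\delta$ by
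\[
1-\alpha_2a\ge0,\qquad1-\alpha_2b\ge0\qquad\text{or}\qquad2-\alpha_2(a+b+1)=0.
\]
By Theorem \ref{t:transfer} and Lemma \ref{l:kernel}, $\tH_k(\N(G))$ is given by counts for $n^{-2/(k+2)}\log^6n\le p\le1$.

At $p=1/2$, w.h.p. every $k+2$ vertices have a common neighbor, and then $\tH_k(\N(G))=0$. So each count in the formula vanishes w.h.p. on $G(n,1/2)$. A count is a multilinear polynomial in the edge indicators whose degree is bounded by a constant $d$. A nonzero polynomial of this kind is nonzero on at least a fraction $2^{-d}$ of the discrete cube. Hence, for large $n$, the counts vanish on every graph with $n$ vertices. This proves (i).

(ii) Let $d_{i,j}=\rk D_{i,j}$. Then $\bE d_{i,j}\le n^{i+j}p^{ij}$. The graph $K_{s,s}$ is balanced and $\beta<2/s$, so w.h.p. $d_{s,s}=(1+o(1))\,n^{2s}p^{s^2}/(s!)^2\to\infty$.

If $k=2s-1$, then $\tH_k\cong E_{s,s}$ and
\[
d_{s,s}-2d_{s-1,s}-d_{s+1,s+1}\le\rk E_{s,s}\le d_{s,s}.
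\]
Here $np^s\to\infty$ and $n^2p^{2s+1}\to0$. If $k=2s-2$, then $\tH_k\cong E'_{s,s}$ and
\[
d_{s,s}-d_{s-1,s-1}-2d_{s+1,s}\le\rk E'_{s,s}\le d_{s,s}.
\]
Here $n^2p^{2s-1}\to\infty$ and $np^s\to0$. In both cases Markov's inequality shows that the subtracted terms are w.h.p. $o(n^{2s}p^{s^2})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:clique}]
The group $\mathsf C_i(\Cl(G))$ has one generator, which lives on the complete hypergraph with $i+1$ vertices, and the usual sign relations. In a complete hypergraph, adding a vertex to a set of size $m\le k+1$ changes $\delta$ by $1-\sum_j\binom m{j-1}\alpha_j\ge0$. So the source, target and cokernel of \eqref{e:homology} have safe presentations. By Theorem \ref{t:transfer} and Lemma \ref{l:kernel}, $\tH_k(\Cl(G))$ is given on the full range by counts of complete hypergraphs. When all $p_j$ equal $1$, the complex is a simplex and these counts vanish. In that case the numbers of embeddings of the complete hypergraphs are linearly independent polynomials in $n$. Hence all coefficients are zero.
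\end{proof}

\begin{proof}[Proof of Corollary \ref{c:wilson}]
Put $\alpha_2=2/(a+b-1)$. The cokernel is a local module with one generator on $K_a$, relations making it invariant under $\Aut(K_a)$, and one relation on $K_b$. We have $a-1\le1/\alpha_2$, and adding $j\le b-a$ vertices to $K_a$ inside $K_b$ changes $\delta$ by $j\big(1-\alpha_2(2a+j-1)/2\big)\ge0$. So the presentation is safe. By Theorem \ref{t:transfer}, the rank and the multiplicity of each $\bZ/q$ are w.h.p. fixed linear combinations of $f_0,\dots,f_a$ throughout the full range.

Wilson's theorem \cite{W} states that, for $n\ge a+b$, the inclusion matrix of $a$-subsets against $b$-subsets of $[n]$ has a diagonal form with entries $\binom{b-i}{a-i}$ of multiplicity $\binom ni-\binom n{i-1}$, for $0\le i\le a$. This is the asserted formula at $p=1$, where $f_i=\binom ni$. These polynomials in $n$ are linearly independent, so the case $p=1$ determines all the coefficients.
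\end{proof}

\end{document}
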